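\documentclass[11pt]{amsart}

\newcommand{\BA}{{\mathbf A}}
\newcommand{\BC}{{\mathbf C}}
\newcommand{\BD}{{\mathbf D}}
\newcommand{\BF}{{\mathbf F}}
\newcommand{\BP}{{\mathbf P}}
\newcommand{\BQ}{{\mathbf Q}}
\newcommand{\BR}{{\mathbf R}}
\newcommand{\BZ}{{\mathbf Z}}
\newcommand{\Qbar}{\overline{\BQ}}
\newcommand{\Fbar}{\overline{\BF}}
\newcommand{\kab}{k^{\mathrm{ab}}}
\newcommand{\Oid}{{\mathfrak O}}
\newcommand{\qid}{{\mathfrak q}}
\newcommand{\Qid}{{\mathfrak Q}}
\newcommand{\rid}{{\mathfrak r}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CX}{{\mathcal X}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\UU}{\operatorname{U}}
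\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand\ra{\rightarrow}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Jacobians modulo every prime]
{Abelian fourfolds that are isogenous to Jacobians modulo every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 11G10; Secondary 14H40, 14G35}
\keywords{Jacobian, isogeny, polarization, local-global principle, Shimura curve}

\begin{abstract}
We show that the local-global principle fails for the property of being
isogenous to a Jacobian. More precisely, we prove that there are absolutely
simple abelian fourfolds over number fields that are not isogenous to
Jacobians, even over $\Qbar$, but that have good reduction everywhere and whose
reduction at every finite place is isogenous, over the residue field itself, to
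the Jacobian of a smooth curve of genus~$4$.
\end{abstract}

\maketitle

\section{Introduction}

By Faltings's isogeny theorem, an abelian variety over a number field is
determined up to isogeny by the isogeny classes of its reductions. We also know
that some abelian varieties over number fields are isogenous to no Jacobian, and
one might hope that such a variety always has a reduction with the same defect.
In other words: If every reduction of $A$ is isogenous to a Jacobian, must $A$
be isogenous to a Jacobian, at least over $\Qbar$? We will show that the answer
is no. Our examples have dimension~$4$, the smallest dimension in which a simple
abelian variety over $\Qbar$ can fail to be isogenous to a Jacobian. Here and
below, a {\it Jacobian\/} is the Jacobian of a smooth, projective, geometrically
connected curve. A few definitions are needed to describe the examples.

Let $\zeta=e^{2\pi i/5}$, let $K=\BQ(\zeta)$, let $\Oid=\BZ[\zeta]$, let
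$F=\BQ(\sqrt5)$, and let $\rid$ be the prime $(\sqrt5)$ of~$F$. Suppose $k$ is a
field that is an algebra over $\Oid[1/5]$. By a {\it $\zeta$-fourfold\/} over
$k$ we mean a $4$-dimensional abelian variety $A$ over $k$, together with an
action of $\Oid$ and a polarization, such that the Rosati involution induces
complex conjugation on $\Oid$ and such that $\zeta$ acts on $\Lie A$ with
eigenvalues
$$\zeta^2,\quad \zeta^3,\quad \zeta^4,\quad \zeta^4.$$
Our number fields $k$ will be subfields of $\BC$ that contain $K$. When
$k\subseteq\BC$, the space $V=H_1(A(\BC),\BQ)$ is $2$-dimensional over $K$, and
the Riemann form can be written uniquely as
$$\psi(x,y)=\Tr_{K/\BQ}\bigl(h(x,y)/(\zeta-\zeta^{-1})^3\bigr)$$
for a Hermitian form $h$ on $V$. The {\it invariant\/} of $A$ is the set of
finite primes of $F$ at which $h$ is anisotropic. The sets that occur as
invariants are the finite sets of odd cardinality whose elements do not split
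in~$K$; we call such sets {\it admissible}.

\begin{theorem}
\label{main}
Let $\Sigma$ be an admissible set that contains $\rid$.
\begin{enumerate}
\item[(a)] Every $\zeta$-fourfold $A$ with invariant $\Sigma$ over a number
field has the following property over some finite extension $k$ of that
field{\rm:} At every finite place $v$ of $k$ the variety $A$ has good reduction,
and the reduction is isogenous over the residue field $\BF_v$ to the Jacobian of
a genus-$4$ curve over~$\BF_v$.
\item[(b)] For all but finitely many $\Sigma$, there is a $\zeta$-fourfold $A$
with invariant $\Sigma$ over a number field such that $\End^0(A_{\Qbar})=K$ and
such that $A_{\Qbar}$ is not isogenous to a Jacobian.
\end{enumerate}
\end{theorem}

There are infinitely many sets $\Sigma$ to which the theorem applies; for
example, we may take $\rid$ together with two rational primes that are congruent
to $\pm2$ modulo~$5$. If $\End^0(A_{\Qbar})=K$ then $A$ is absolutely simple,
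and changing the polarization only multiplies $h$ by an element of~$F$, so the
isogeny class of $A_{\Qbar}$ determines $\Sigma$ up to $\Gal(F/\BQ)$. Thus we
obtain infinitely many geometric isogeny classes of counterexamples. Every Euler
factor of the $L$-function of one of them comes from the zeta function of a
curve of genus~$4$. Our proof does not identify the finitely many sets that must
be excluded in part~(b), so the examples are not explicit.

The reason behind the theorem is that a reduction of $A$ has more polarizations
than $A$ does, and we can choose one for which all of the invariant except
$\rid$ disappears. Section~\ref{section-recognizing} relates principally
polarized $\zeta$-fourfolds to Jacobians. We will prove part~(a) in
Section~\ref{section-local}, and part~(b) in Sections~\ref{section-curves}
and~\ref{section-global}.

The question of whether every abelian variety over $\Qbar$ is isogenous to a
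Jacobian goes back to Katz and Oort. Chai and Oort~\cite{chai-oort} gave a
negative answer in each dimension $g\ge4$ under the Andr\'e--Oort conjecture,
Tsimerman~\cite{tsimerman:jacobian} made their argument unconditional, and other
proofs were found by Masser and Zannier~\cite{masser-zannier} and by Shankar and
Tsimerman~\cite{st:global}. Over $\Fbar_p$ one expects the opposite in small
dimension. The heuristics of Shankar and Tsimerman~\cite{st:finite} lead to the
conjecture that every abelian fourfold over $\Fbar_p$ is isogenous to a product
of Jacobians; see \cite[Conjecture~5.20]{dkrv}, where it is also pointed out
that this is false over a given finite field. The conjecture thus predicts that
the geometric form of the local-global principle fails, but we know of no
earlier proof that it does. We neither use nor prove the conjecture. The family
of curves in Section~\ref{section-recognizing} was studied by
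Shimura~\cite{shimura} and by de~Jong and Noot~\cite{dejong-noot}. The methods
of Section~\ref{section-local} are those of Honda--Tate theory~\cite{tate:honda},
in the form used for points of Shimura varieties by Zink~\cite{zink} and
Kottwitz~\cite{kottwitz}. The idea in Section~\ref{section-global} of combining
Zywina's theorem on Galois images~\cite{zywina} with a B\'ezout argument is due
to Shankar and Tsimerman~\cite[Section~6]{st:global}, who apply it to curves
with large symplectic monodromy.

\section{Recognizing Jacobians among principally polarized $\zeta$-fourfolds}
\label{section-recognizing}

We begin with some standard facts about the forms $h$. For $j\in(\BZ/5\BZ)^*$
let $\sigma_j$ be the embedding of $K$ that takes $\zeta$ to $\zeta^j$. Our
condition on $\Lie A$ says that $h$ is definite, of a sign that does not depend
on $A$, at the real place of $F$ below $\sigma_1$, and that $h$ is indefinite at
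the other real place. A Hermitian plane is anisotropic at a place exactly when
$-\det h$ is not a local norm there. So Hilbert reciprocity shows that
invariants are admissible, and Landherr's classification of Hermitian forms
shows that every admissible $\Sigma$ comes from a plane $(V,h)$ with these
signatures, unique up to isometry.

We let $\UU$ and $\SU$ be the unitary and special unitary groups of $(V,h)$,
viewed as groups over $\BQ$. The group $\SU(\BR)$ is not compact, so $\SU$
satisfies strong approximation. Let $\BD$ be the set of $K$-linear complex
structures on $V\otimes\BR$ for which $\psi$ is a Riemann form. This is a disk
on which $\SU(\BR)$ acts transitively. A point of $\BD$ and an $\Oid$-lattice in
$V$ on which $h$ is integral give a $\zeta$-fourfold with invariant $\Sigma$.
Since $(\zeta-\zeta^{-1})^3$ generates the different of $K$, the polarization is
principal if and only if the lattice is unimodular for~$h$.

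We use a subscript $\qid$ to denote completion at a prime $\qid$ of $F$. The
extension $K/F$ is tamely ramified at $\rid$ and unramified at the other finite
primes. It follows (see~\cite{jacobowitz}) that $V_\qid$ contains a unimodular
lattice if and only if $\qid\notin\Sigma$ or $\qid=\rid$, that any two
unimodular lattices in $V_\qid$ are isometric, and that each of them has an
orthogonal basis.

For $t\ne0,1$ in a field over $\Oid[1/5]$, let $C_t$ be the genus-$4$ curve
$$y^5=x(x-1)(x-t),$$
and let $\zeta$ act on $\Jac C_t$ through the automorphism
$s(x,y)=(x,\zeta^{-1}y)$. The regular differentials are spanned by $dx/y^2$,
$dx/y^3$, $dx/y^4$, and $x\,dx/y^4$, so $\Jac C_t$ is a principally polarized
$\zeta$-fourfold. The exponents of the cover $C_t\ra\BP^1$ are $(1,1,1,2)$, and
no two of them sum to $0$ modulo~$5$. Therefore, if $t$ specializes to $0$, $1$,
or $\infty$ in a residue characteristic other than~$5$, the stable reduction of
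$C_t$ consists of two cyclic quintic covers of $\BP^1$, each with three branch
points, meeting in one point. Every such cover is geometrically isomorphic to
the genus-$2$ curve $y^5=x(x-1)$, whose Jacobian we denote by~$J_0$.

The following proposition is essentially contained in~\cite{shimura}
and~\cite{dejong-noot}.

\begin{proposition}
\label{complex}
Every principally polarized $\zeta$-fourfold over $\BC$ is isomorphic to some
$\Jac C_t$, with finitely many exceptions. The abelian variety underlying each
exception is $J_0^2$.
\end{proposition}

\begin{proof}
All of these fourfolds have invariant $\{\rid\}$, so they come from unimodular
lattices in a single plane $V$. If $\Lambda$ and $\Lambda'$ are two such
lattices, then $\Lambda'=g\Lambda$ for some $g\in\UU(\BA_f)$. By Hilbert's
Theorem~90 and the fact that $K$ has class number~$1$, we can write
$\det g=(c/\bar c)(u/\bar u)$ with $c\in K^*$ and with $u$ a unit id\`ele. Using
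orthogonal bases, we find an element of $\UU(\BQ)$ of determinant $c/\bar c$ and
an element of the ad\`elic stabilizer of $\Lambda$ of determinant $u/\bar u$.
Thus we may assume that $\det g=1$, and then strong approximation shows that
$\Lambda$ and $\Lambda'$ are isometric.

Our fourfolds are therefore parametrized by a connected Riemann surface, the
quotient of $\BD$ by the isometry group of $\Lambda$. The description of the
stable reductions shows that $t\mapsto\Jac C_t$ extends to a holomorphic map
from $\BP^1$ to this surface, under which $0$, $1$, and $\infty$ go to $J_0^2$
with a product polarization. The map is not constant, so it is surjective.
\end{proof}

\begin{proposition}
\label{finite}
There is an integer $M>0$ such that the following holds for all but finitely
many primes $p${\rm:} If $B$ is a principally polarized $\zeta$-fourfold over a
finite field $\BF$ of characteristic $p$, and if all of the points of $B[5M]$
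are $\BF$-rational, then $B$ is isogenous over $\BF$ to the Jacobian of a curve
over~$\BF$.
\end{proposition}

\begin{proof}
Call a principally polarized $\zeta$-fourfold {\it good\/} if it is
geometrically isomorphic to some $\Jac C_t$. By an {\it $M$-neighbor\/} of $B$
we mean the quotient of $B$ by an $\Oid$-stable maximal isotropic subgroup of
$B[M]$, with its induced principal polarization.

Suppose first that $B$ is complex, given by a lattice $\Lambda$ and a point
$z\in\BD$. Since $\SU(\BQ)$ is dense in $\SU(\BR)$, there is a $g\in\SU(\BQ)$
such that $(g\Lambda,z)\cong(\Lambda,g^{-1}z)$ is good. If
$m\Lambda\subseteq g\Lambda\subseteq m^{-1}\Lambda$, then the quotient of $B$ by
$m^{-1}g\Lambda/\Lambda$ is a good $m^2$-neighbor of $B$. By
Proposition~\ref{complex} we can take $g=1$ for all but finitely many $B$, so a
single $m$ works for every~$B$. Let $M=m^2$.

The moduli stack $\CM$ of principally polarized $\zeta$-fourfolds is of finite
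type over $\Oid[1/5M]$, and passing to $M$-neighbors is a finite correspondence
on~$\CM$. The good points are the image of the $t$-line, so by Chevalley's
theorem the points with no good $M$-neighbor form a constructible set. This set
has no points of characteristic~$0$, so it lies over finitely many primes. We
exclude these primes and the divisors of~$5M$.

Now let $B$ be as in the proposition. Every $M$-neighbor of $B$ is defined over
$\BF$ and has rational $5$-torsion, so we may assume that $B$ is good and that
$B[5]$ is rational. By Serre's form of Torelli's theorem
\cite[Appendix]{lauter}, there is a model $C$ of $C_t$ over $\BF$ such that
$\Jac C$ is either $B$ or its quadratic twist. In either case the action of
$\zeta$ on $\Jac C$ is $\BF$-rational, so $s$ is $\BF$-rational. Thus Frobenius
permutes the four fixed points $P_0$, $P_1$, $P_t$, $P_\infty$ of~$s$. It fixes
$P_\infty$, because $s$ acts on the tangent space there by $\zeta^2$ and on the
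other three tangent spaces by $\zeta^{-1}$.

The class of $P_0-P_\infty$ is killed by $5$. If $\Jac C$ were the quadratic
twist of~$B$, Frobenius would negate this class, and we would have
$P_0+P\sim2P_\infty$, where $P$ is the image of $P_0$. The Weierstrass semigroup
at $P_\infty$ would then contain~$2$. It also contains $3$, the order of the
pole of $y$, and this is impossible in genus~$4$. Hence $\Jac C\cong B$.
\end{proof}

\section{Proof that the reductions are isogenous to Jacobians}
\label{section-local}

Let $A$ be a $\zeta$-fourfold with invariant $\Sigma\ni\rid$ over a number
field~$k$, and let $\lambda$ be its polarization. Put
$\Sigma'=\Sigma\setminus\{\rid\}$, let $D$ be the product of the rational primes
below the elements of $\Sigma'$, and let $N=15MD$. Part~(a) of
Theorem~\ref{main} allows us to enlarge $k$ and to replace $A$ by an isogenous
variety. So we may assume that $H_1(A(\BC),\BZ)$ is unimodular at every prime
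outside $\Sigma'$, and that the points of $A[N]$ are $k$-rational.

Since $A[15]$ is rational, $A$ has semistable reduction at every place. The
character group of the toric part of the reduction is an $\Oid$-module. If it
were nonzero, the Lie algebra of the torus in the Raynaud extension would
contribute all four eigenvalues $\zeta^j$ to $\Lie A$. But the eigenvalue
$\zeta$ does not occur, so $A$ has good reduction everywhere.

Fix a place $v$ of residue characteristic $p$, let $A_v$ be the reduction of
$A$, and let $\pi$ be its Frobenius endomorphism. We claim that $\End^0(A_v)$
has a commutative subalgebra $L\ne K$ that contains $K[\pi]$ and is stable under
the Rosati involution. If $\pi\notin K$ we take $L=K[\pi]$. If $\pi\in K$, then
by Tate's theorem~\cite{tate:end} the centralizer of $K$ has dimension $4$
over~$K$; it is spanned over $K$ by its symmetric elements, and we adjoin to $K$
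one that does not lie in~$F$. The Rosati involution is positive, so $L$ is
semisimple, and therefore $L$ has dimension $2$ over $K$. We have
$L=K\otimes_F L^+$, where the algebra $L^+$ of symmetric elements is either
$F\times F$ or a totally real quadratic extension of~$F$. For $\ell\ne p$ we
identify $V\otimes\BQ_\ell$ with the rational Tate module of $A_v$. It is free
of rank~$1$ over $L\otimes\BQ_\ell$, and $h(bx,y)=h(x,\bar by)$ for $b\in L$.

Part~(a) will follow from three lemmas. The first produces a new polarization,
the second uses it at all but finitely many places, and the third deals with the
places that remain. For $a\in L^+$ we write $h_a(x,y)=h(ax,y)$.

\begin{lemma}
\label{twist}
Let $S$ be a finite set of primes of $F$ of even cardinality. Suppose that for
every $\qid\in S$ we are given a free $L_\qid$-module of rank~$1$ with an
anisotropic $K_\qid$-Hermitian form $h$ that satisfies $h(bx,y)=h(x,\bar by)$
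for $b\in L$. Then above every $\qid\in S$ there is a prime of $L^+$ that does
not split in $L$. Moreover, there is a totally positive $a\in L^+$ such that $a$
is a norm from $L_\qid$ for every $\qid\notin S$ and such that $h_a$ is
isotropic for every $\qid\in S$.
\end{lemma}

\begin{proof}
If every prime of $L^+$ above $\qid$ were split, $L_\qid$ would contain a
nonzero idempotent $e$ with $e\bar e=0$, and the image of $e$ would be
isotropic. So we can choose one nonsplit prime above each $\qid\in S$. If
$L^+=F\times F$, we choose them all in the first factor. We have chosen an even
number of primes, so by class field theory there is an invertible $a\in L^+$
that fails to be a local norm from $L$ at exactly these places. In particular
$a$ is totally positive. Now $\det h_a=N_{L^+/F}(a)\det h$, and the norm residue
symbols satisfy
$$\bigl(N_{L^+/F}(a),K/F\bigr)_\qid=\prod_{\Qid\mid\qid}(a,L/L^+)_\Qid.$$
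The product is $-1$ when $\qid\in S$, so $h_a$ is isotropic there.
\end{proof}

\begin{lemma}
\label{most-places}
If $p\nmid N$, then $A_v$ is isogenous over $\BF_v$ to a principally polarized
$\zeta$-fourfold $B$ such that all of the points of $B[5M]$ are
$\BF_v$-rational.
\end{lemma}

\begin{proof}
Let $a$ be the element given by Lemma~\ref{twist} for $S=\Sigma'$. It is a norm
from $L\otimes\BQ_p$, so by weak approximation we can multiply it by a norm from
$L$ and arrange that it is a unit in $\End(A_v)\otimes\BZ_p$. For every prime
$\qid\nmid p$ of $F$ we will find an $\Oid$-lattice $T'_\qid\subset V_\qid$ that
is unimodular for $h_a$ and satisfies
\begin{equation}
\label{congruence}
(\pi-1)T'_\qid\subseteq 5M\,T'_\qid.
\end{equation}
Let $T_\qid$ be the $\qid$-part of the Tate module of $A_v$, and note that
$\pi-1\in N\End(A_v)$.

Suppose $\qid\notin\Sigma'$. If $aT_\qid=T_\qid$, as happens for almost all
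$\qid$, we take $T'_\qid=T_\qid$. Otherwise we write $a=b\bar b$ with
$b\in L_\qid$ and take $T'_\qid=b^{-1}T_\qid$. This lattice is unimodular for
$h_a$, and it satisfies~\eqref{congruence} because $b$ commutes with~$\pi$.

Suppose $\qid\in\Sigma'$. Then $\qid$ is inert in $K$, and the rational prime
$\ell$ below it is a uniformizer. Let $R$ be the maximal order of $L_\qid$, let
$P$ be maximal among the $R$-lattices on which $h_a$ is integral, and let
$P^\vee$ be its dual. Let $n\ge0$ be minimal with $\ell^nP^\vee\subseteq P$. If
$n\ge2$ then $P+\ell^{n-1}P^\vee$ is a larger integral $R$-lattice, so in fact
$\ell P^\vee\subseteq P$. Thus $P^\vee/P$ is a nondegenerate Hermitian space
over the finite field $\Oid/\qid\Oid$. Its dimension is the valuation of the
determinant of $P$, which is even because $h_a$ is isotropic. If the dimension
is $0$ we take $T'_\qid=P$, and if it is $2$ we take $T'_\qid$ to be the
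preimage of an isotropic line. In both cases $T'_\qid$ is unimodular. Since
$(\pi-1)/5M$ lies in $\ell R$ it maps $P^\vee$ into $P$, and this
gives~\eqref{congruence}.

The lattices $T'_\qid$ are stable under Frobenius, so they define an abelian
variety $B$ over $\BF_v$ with an action of $\Oid$ and an $\Oid$-linear
prime-to-$p$ quasi-isogeny to $A_v$. In particular $\Lie B\cong\Lie A_v$. Since
$a$ is totally positive, $\lambda a$ pulls back to a positive rational multiple
of a polarization on~$B$. The pullback induces an isomorphism on the $\ell$-adic
Tate modules for $\ell\neq p$ by construction, and on the $p$-divisible group
because $\lambda$ and $a$ do. So it is a principal polarization. Finally,
\eqref{congruence} says that $B[5M]$ is rational.
\end{proof}

\begin{lemma}
\label{all-places}
For every $v$, the variety $A_v$ is isogenous over $\Fbar_p$ to a Jacobian.
\end{lemma}

\begin{proof}
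Kudo, Harashita, and Senda~\cite{khs} show that there is a smooth supersingular
curve of genus $4$ in every positive characteristic, so we may assume that $A_v$
is not supersingular.

Fix an embedding $\Qbar\ra\Qbar_p$ that induces $v$. Let $u_j$ be the $p$-adic
place of $K$ induced by $\sigma_j$, and for each $p$-adic place $w$ of $L$ let
$H_w$ be the set of homomorphisms $L\ra\Qbar$ that induce~$w$. Up to isogeny,
the $p$-divisible group of $A_v$ is a product of isoclinic groups $X_w$ of
height $\#H_w$. If $n_w$ is the dimension of $X_w$, then
$n_w+n_{\bar w}=\#H_w$. Note that
\begin{equation}
\label{no-multiplicative}
n_w<\#H_w\quad\text{whenever $w$ lies over $u_1$.}
\end{equation}
For otherwise the $u_1$-part of the $p$-divisible group would have a nonzero
multiplicative part. That part lifts to an $\Oid$-stable subgroup of the
$p$-divisible group of $A$, and it would contribute the eigenvalue $\zeta$ to
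$\Lie A$.

Let $\tau$ and $\tau'$ be the two extensions of $\sigma_2$ to $L$, and let
$\Phi$ be the CM type that consists of $\tau$, the conjugate of $\tau'$, and
both extensions of $\sigma_4$. We claim that $\tau$ and $\tau'$ can be labeled
so that
\begin{equation}
\label{slopes}
\#(\Phi\cap H_w)=n_w\quad\text{for every $w$.}
\end{equation}
This equality is automatic if $w=\bar w$, and in general it holds for $\bar w$
if it holds for~$w$. There are three cases.

If $p\equiv1\bmod5$, the places $u_j$ are distinct. The sum of the $n_w$ over
$u_1$ is~$0$ and the sum over $u_2$ is~$1$. We choose $\tau$ to induce the place
over $u_2$ with $n_w=1$.

If $p\equiv4\bmod5$, then $u_1=u_4$ and $u_2=u_3$. For a place $w\ne\bar w$ over
$u_1$, the set $H_w$ consists of one extension of $\sigma_1$ and one of
$\sigma_4$, and~\eqref{no-multiplicative} gives $n_w=n_{\bar w}=1$, as
required. Since $A_v$ is not supersingular, there must be a place $w\ne\bar w$
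over $u_2$ with $n_w=2$. We choose $\tau\in H_w$. Then $\tau'\in H_{\bar w}$, so
that $H_w\subseteq\Phi$.

In the remaining cases, which include $p=5$, the field $K$ has only one place
over $p$. Since $A_v$ is not supersingular, $L$ has two places $w\ne\bar w$
over~$p$, and by~\eqref{no-multiplicative} we can order them so that $n_w=3$. We
choose $\tau\in H_w$. Then $H_w$ contains one extension of each $\sigma_j$, and
all but the extension of $\sigma_1$ lie in~$\Phi$. This proves the claim.

Let $A'$ be an abelian variety over $\Qbar$ with complex multiplication of type
$\Phi$ by the maximal order of $L$. By~\eqref{slopes} and the Shimura--Taniyama
formula, some power of the Frobenius element of the reduction of $A'$ is equal
to a power of $\pi$, so the reduction is $L$-linearly isogenous to $A_v$ over
$\Fbar_p$; see~\cite{tate:honda}. Any two polarizations that induce complex
conjugation on $L$ differ by a totally positive element of $L^+$. We can
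therefore polarize $A'$ in such a way that the isogeny respects the
polarizations up to a rational factor. Then $A'$ is a $\zeta$-fourfold, and a
comparison of Tate modules shows that its invariant agrees with $\Sigma$ away
from $p$. This invariant contains $\rid$: that is clear if $p\ne5$, and if $p=5$
it follows because both invariants have odd cardinality.

If $p$ were $5$, the only prime of $L^+$ above $\rid$ would split in $L$, and as
in the proof of Lemma~\ref{twist} the form of $A'$ would be isotropic at $\rid$.
So $p\ne5$. Apply Lemma~\ref{twist} to the form of $A'$, with $S$ the set of
elements of its invariant other than~$\rid$. We obtain a new polarization of
$A'$ whose invariant is $\{\rid\}$. Hence $A'$ is isogenous to a principally
polarized $\zeta$-fourfold, and by Proposition~\ref{complex} it is isogenous to
$J_0^2$ or to $\Jac C_t$ for some $t\in\Qbar$.

In the second case we are done if $t$ does not reduce to $0$, $1$, or $\infty$.
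In all other cases $A_v$ is geometrically isogenous to the reduction of $J_0^2$.
Then $p\ne2$, because $J_0$ is supersingular in characteristic~$2$. For
$p\ne2,5$ the curve $y^2=x^{10}+1$ is smooth of genus $4$. Its Jacobian is
isogenous to the product of those of $y^2=x^5+1$ and $y^2=x(x^5+1)$, and each
factor is geometrically isomorphic to~$J_0$.
\end{proof}

By Lemma~\ref{most-places} and Proposition~\ref{finite}, the conclusion of
Theorem~\ref{main}(a) holds at all but finitely many places of $k$, and it
continues to hold above these places when $k$ is enlarged. For each remaining
place $v$, the curve and the isogeny of Lemma~\ref{all-places} are defined over
some finite extension of $\BF_v$. By adjoining suitable roots of unity to $k$,
we can ensure that the residue field of every place above $v$ contains this
extension. This completes the proof of part~(a).

\section{Proof that few of the Shimura curves lie in the Torelli locus}
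\label{section-curves}

Let $\CA_4$ be the moduli space of principally polarized abelian fourfolds in
characteristic~$0$, and let $\CT\subset\CA_4$ be the closure of the locus of
Jacobians. Let $(V,h)$ be the plane attached to an admissible set $\Sigma$.
Suppose $a\in F$ is totally positive and $\Lambda\subset V$ is a $\BZ$-lattice,
not necessarily stable under $\Oid$, that is self-dual for the form
$\psi_a(x,y)=\psi(ax,y)$. Then $\BD$ maps to a curve $Z(a,\Lambda)$ in $\CA_4$,
and this curve is a special subvariety. (See~\cite{moonen-oort} for the basic
properties of special subvarieties.) We say that $\Sigma$ is {\it exceptional\/}
if $Z(a,\Lambda)\subseteq\CT$ for some $a$ and~$\Lambda$. For instance,
$\{\rid\}$ is exceptional.

\begin{proposition}
\label{exceptional}
Only finitely many admissible sets are exceptional.
\end{proposition}

We will deduce this from two known theorems. The first is the Andr\'e--Oort
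conjecture for $\CA_g$, proven by Tsimerman~\cite{tsimerman:ao}: A closed
subvariety of $\CA_g$ contains only finitely many maximal special subvarieties.
The second is due to Bainbridge and M\"oller~\cite[Theorem~1.1]{bm}: No
component of the locus in $\CA_4$ of varieties with real multiplication by an
order in a totally real quartic field lies generically in the locus of
Jacobians.

\begin{lemma}
\label{maximal}
If $Z(a,\Lambda)\subseteq\CT$, then $Z(a,\Lambda)$ is a maximal special
subvariety of $\CT$, and its very general point has endomorphism algebra~$K$.
\end{lemma}

\begin{proof}
Each point of $\BD$ gives a homomorphism from the unit circle to $\UU(\BR)$, and
the generic Hodge group of $\BD$ is the smallest $\BQ$-subgroup of $\UU$ through
which all of these factor. This group is normalized by $\SU(\BQ)$ and is not
central, so it contains the almost simple group $\SU$. Its image under the
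determinant is nontrivial, because the circle acts by scalars at the definite
place. The norm-one torus of $K/F$ has no nontrivial proper $\BQ$-subtorus,
because a generator of $\Gal(K/\BQ)$ acts on its rank-$2$ character group with
square~$-1$. Thus the generic Hodge group is $\UU$. The commutant of $\UU$ is
$K$, which proves the second statement.

Let $W$ be a special subvariety with $Z(a,\Lambda)\subsetneq W\subseteq\CT$.
Then $W$ is the image of an orbit of $H(\BR)^+$ that contains $\BD$, where $H$
is the generic Hodge group of the orbit. It is a connected $\BQ$-subgroup of the
symplectic group of $\psi_a$ that properly contains $\UU$. Write
$V\otimes\BC=\bigoplus V_j$, with $K$ acting on $V_j$ through $\sigma_j$. The
complexified symplectic Lie algebra is $\Sym^2(V\otimes\BC)$, which decomposes
as
$$(V_1V_4\oplus V_2V_3)\ \oplus\ \bigoplus_j\Sym^2V_j\ \oplus\
\bigoplus_jV_jV_{2j}.$$
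The first summand is $\Lie\UU_\BC$. The other eight are irreducible and pairwise
nonisomorphic as representations of $\UU_\BC=\GL_2\times\GL_2$, and they form
two Galois orbits, as displayed. So $\Lie H_\BC$ contains at least one of the
two orbits. Since $[V_1V_2,V_1V_3]=\Sym^2V_1$, it contains every $\Sym^2V_j$ in
either case. Therefore $H$ contains the group of all $F$-linear symplectic
automorphisms of~$V$, and $W$ contains the image of every $F$-linear complex
structure for which $\psi_a$ is a Riemann form.

Write $\psi_a=\Tr_{F/\BQ}\psi_F$ for an $F$-bilinear symplectic form $\psi_F$,
and let $F'$ be a totally real quadratic extension of $F$. All $4$-dimensional
symplectic spaces over $F$ are isomorphic, so we may identify $(V,\psi_F)$ with
$(F'^2,\Tr_{F'/F}\det)$. The $F'$-linear complex structures then give a
component of a real multiplication locus that lies in $W$, and hence in $\CT$.
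Its very general point is a simple abelian variety, and so is a Jacobian. This
contradicts the theorem of Bainbridge and M\"oller.
\end{proof}

\begin{proof}[Proof of Proposition~{\rm\ref{exceptional}}]
By Lemma~\ref{maximal} and Tsimerman's theorem, only finitely many curves in
$\CT$ are of the form $Z(a,\Lambda)$. A very general point of such a curve has
endomorphism algebra $K$, so it determines $\Sigma$ up to $\Gal(F/\BQ)$.
\end{proof}

\section{Proof that some of the fourfolds are not isogenous to Jacobians}
\label{section-global}

Fix an admissible set $\Sigma$ that is not exceptional, and an $\Oid$-lattice
$\Lambda_0\subset V$ on which $h$ is integral. Let $\Gamma$ be the group of
isometries of $\Lambda_0$ that are congruent to $1$ modulo~$3$. It is
torsion-free, and it lies in $\SU(\BQ)$ because its determinants are roots of
unity congruent to $1$ modulo~$3$. Since $h$ is anisotropic over $K$, the
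quotient $Y=\Gamma\backslash\BD$ is a smooth projective curve. It is a component
of a fine moduli space of $\zeta$-fourfolds with level-$3$ structure, so $Y$ and
the universal $\zeta$-fourfold $\CX\ra Y$ with its level structure are defined
over a number field~$k$. Let $e$ be the degree of the Hodge bundle of $\CX$.

Let $\rho$ be the representation of the \'etale fundamental group of $Y$ on the
ad\`elic Tate module $\Lambda_0\otimes\widehat\BZ$. The image $G$ of the
geometric fundamental group is the closure of $\Gamma$. By strong approximation,
$G$ consists of all elements of $\SU(\BA_f)$ that preserve
$\Lambda_0\otimes\widehat\BZ$ and are congruent to $1$ modulo~$3$. The whole
image of $\rho$ consists of unitary similitudes congruent to $1$ modulo $3$, and
the multiplier and the $K$-determinant of $\rho$ are abelian characters of
$\Gal(\Qbar/k)$. Thus, if $\kab$ is the maximal abelian extension of $k$, we
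have
\begin{equation}
\label{monodromy}
\rho\bigl(\pi_1(Y_{\kab})\bigr)=G.
\end{equation}
For $y\in Y(\Qbar)$ we let $\rho_y$ be the specialization of $\rho$ at $y$.

\begin{lemma}
\label{points}
There are points $y\in Y(\Qbar)$, with $[\kab(y):\kab]$ arbitrarily large, such
that $\rho_y$ maps $\Gal(\Qbar/\kab(y))$ onto $G$.
\end{lemma}

\begin{proof}
A Lefschetz pencil gives a map $\varphi\colon Y\ra\BP^1$ over $k$, of degree
$d\ge3$ as large as we like, such that every geometric fiber contains an
unramified point. Let $O\subset\BP^1$ be the complement of the branch locus. The
Weil restriction of $\CX$ along $\varphi$ is an abelian scheme over~$O$. Let
$\Pi$ and $\Pi^g$ be the images of the arithmetic and geometric fundamental
groups of $O$ in the automorphism group of its ad\`elic Tate module. Zywina's
theorem \cite[Theorem~1.1]{zywina}, which applies to every abelian scheme over
an open subset of a projective space over a number field, says that there is a
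constant $c$ such that the Galois image $\Pi_u$ has index at most $c$ in $\Pi$
for all $u\in O(k)$ in a set of density~$1$ (with respect to the height).

The group $\Pi^g$ is topologically finitely generated, so the intersection of
its open subgroups of index at most $c$ is open in $\Pi^g$. This intersection is
normal in $\Pi$ and lies in each of these groups $\Pi_u$. The Tate module of the
Weil restriction is the sum of the Tate modules of the $d$ fibers of $\CX$, and
the stabilizer in $\Pi^g$ of a summand acts on that summand through~$G$. It
follows that there is an open normal subgroup $G_1$ of $G$ that lies in the
image of $\rho_y$ for every $y$ above every $u$ in our set. The closed
commutator subgroup $G_2$ of $G_1$ then lies in the image of
$\Gal(\Qbar/\kab(y))$. Also, $G_2$ is open in $G$, because the Lie algebra of
$\SU$ is perfect and because for almost all primes $\qid$ of $F$ the group $G_1$
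contains the perfect group $\SL_2$ of the ring of integers of $F_\qid$.

Let $Y_2\ra Y$ be the \'etale Galois cover with group $G/G_2$.
By~\eqref{monodromy} it is defined over a finite extension $k_2$ of $k$ inside
$\kab$, and it is geometrically connected. Let $\Delta$ and $\Delta^g$ be the
arithmetic and geometric monodromy groups of $Y_2\ra\BP^1$ over $k_2$. We claim
that the commutator subgroup of $\Delta^g$ is transitive on the fiber. Indeed,
$\Delta^g$ permutes the orbits of this subgroup transitively through an abelian
quotient, so an element that fixes one orbit fixes them all. Every inertia
element has a fixed point, by our choice of $\varphi$, and inertia elements
generate $\Delta^g$. So there is only one orbit.

By Hilbert's irreducibility theorem, $\Gal(\Qbar/k_2)$ acts through all of
$\Delta$ on the fiber of $Y_2$ above $u$, for all $u\in O(k)$ outside a thin
set, and thin sets have density~$0$; see \cite[Chapter~3]{serre}. Choose $u$
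that satisfies both this condition and Zywina's. The group $\Gal(\Qbar/\kab)$
contains the commutator subgroup of $\Gal(\Qbar/k_2)$, so it is transitive on
this fiber. Therefore a point $y\in Y$ above $u$ has degree $d$ over $\kab$, and
$\Gal(\Qbar/\kab(y))$ maps onto $G/G_2$. Its image contains $G_2$, so the image
is~$G$.
\end{proof}

Let $y$ be a point as in Lemma~\ref{points} whose degree $d$ over $\kab$ is
greater than~$8e$, and let $A$ be the fiber of $\CX$ at $y$. We will show that
$A$ has the properties listed in Theorem~\ref{main}(b).

The algebra $\End^0(A_{\Qbar})$ commutes with an open subgroup of $G$, so it
lies in the commutant of $\SU$ in $\End_\BQ V$. This commutant is a quaternion
algebra over $F$ that contains $K$. If $\End^0(A_{\Qbar})$ were larger than $K$
it would be the whole quaternion algebra, in which $\zeta$ and $\zeta^{-1}$ are
conjugate. That cannot happen, because they have different eigenvalues on
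$\Lie A$. Thus $\End^0(A_{\Qbar})=K$, and every Riemann form of $A$ is $\psi_a$
for some totally positive $a\in F$.

Suppose that $A_{\Qbar}$ were isogenous to a Jacobian. Then there would be a
lattice $\Lambda\supseteq\Lambda_0$, self-dual for some $\psi_a$, such that the
quotient of $A$ by the subgroup $H=\Lambda/\Lambda_0$ gives a point of~$\CT$.
Choose an integer that kills $H$, and consider the finite \'etale cover of
$Y_{\kab}$ that parametrizes the subgroups of the fibers of $\CX$ killed by this
integer. Let $Y'$ be the component that contains the point $y'=(y,H)$.
By~\eqref{monodromy} the curve $Y'$ is geometrically connected, and its degree
$n$ over $Y$ is the size of the $G$-orbit of $H$. Dividing $\CX$ by the
tautological subgroup gives an abelian scheme over $Y'$ on which $\psi_a$
induces a principal polarization. In this way we get a morphism
$f\colon Y'\ra\CA_4$, defined over $\kab$, whose image is $Z(a,\Lambda)$.

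The locus $\CT$ is defined over $\BQ$ and contains $f(y')$, so $f^{-1}(\CT)$
contains every conjugate of $y'$ over $\kab$. By our choice of $y$, there are
$dn$ such conjugates. On the other hand, Igusa~\cite{igusa} proved that $\CT$ is
the zero locus of the Schottky form, a Siegel modular form of weight~$8$. This
form does not vanish identically on $Y'$, because $\Sigma$ is not exceptional.
Isogenies in characteristic $0$ do not change the Hodge bundle, so the form is a
nonzero section of a line bundle of degree $8en$ on $Y'$. We find that
$dn\le8en$, contrary to our choice of~$d$.

So $A_{\Qbar}$ is not isogenous to a Jacobian. By Proposition~\ref{exceptional}
this argument applies to all but finitely many $\Sigma$, and the proof of
Theorem~\ref{main} is complete.

\begin{thebibliography}{99}

\bibitem{bm}
M.~Bainbridge and M.~M\"oller,
{\it The locus of real multiplication and the Schottky locus},
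J. Reine Angew. Math. {\bf 686} (2014), 167--186; arXiv:1107.3832.

\bibitem{chai-oort}
C.-L.~Chai and F.~Oort,
{\it Abelian varieties isogenous to a Jacobian},
Ann. of Math. (2) {\bf 176} (2012), 589--635.

\bibitem{dkrv}
T.~Dupuy, K.~Kedlaya, D.~Roe, and C.~Vincent,
{\it Isogeny classes of abelian varieties over finite fields in the LMFDB},
arXiv:2003.05380.

\bibitem{igusa}
J.-I.~Igusa,
{\it On the irreducibility of Schottky's divisor},
J. Fac. Sci. Univ. Tokyo Sect. IA Math. {\bf 28} (1981), 531--545.

\bibitem{jacobowitz}
R.~Jacobowitz,
{\it Hermitian forms over local fields},
Amer. J. Math. {\bf 84} (1962), 441--465.

\bibitem{dejong-noot}
A.~J. de~Jong and R.~Noot,
{\it Jacobians with complex multiplication},
Arithmetic algebraic geometry (Texel, 1989), Progr. Math. {\bf 89},
Birkh\"auser, 1991, 177--192.

\bibitem{kottwitz}
R.~E. Kottwitz,
{\it Points on some Shimura varieties over finite fields},
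J. Amer. Math. Soc. {\bf 5} (1992), 373--444.

\bibitem{khs}
M.~Kudo, S.~Harashita, and H.~Senda,
{\it The existence of supersingular curves of genus $4$ in arbitrary
characteristic}, Res. Number Theory {\bf 6} (2020), article~44.

\bibitem{lauter}
K.~Lauter,
{\it Geometric methods for improving the upper bounds on the number of rational
points on algebraic curves over finite fields}, with an appendix by J.-P.~Serre,
J. Algebraic Geom. {\bf 10} (2001), 19--36.

\bibitem{masser-zannier}
D.~Masser and U.~Zannier,
{\it Abelian varieties isogenous to no Jacobian},
Ann. of Math. (2) {\bf 191} (2020), 635--674.

\bibitem{moonen-oort}
B.~Moonen and F.~Oort,
{\it The Torelli locus and special subvarieties}, arXiv:1112.0933.

\bibitem{serre}
J.-P.~Serre,
{\it Topics in Galois theory}, Jones and Bartlett, 1992.

\bibitem{st:finite}
A.~N. Shankar and J.~Tsimerman,
{\it Unlikely intersections in finite characteristic},
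Forum Math. Sigma {\bf 6} (2018), e13.

\bibitem{st:global}
A.~N. Shankar and J.~Tsimerman,
{\it Abelian varieties not isogenous to Jacobians over global fields},
arXiv:2105.02998.

\bibitem{shimura}
G.~Shimura,
{\it On purely transcendental fields of automorphic functions of several
variables}, Osaka J. Math. {\bf 1} (1964), 1--14.

\bibitem{tate:end}
J.~Tate,
{\it Endomorphisms of abelian varieties over finite fields},
Invent. Math. {\bf 2} (1966), 134--144.

\bibitem{tate:honda}
J.~Tate,
{\it Classes d'isog\'enie des vari\'et\'es ab\'eliennes sur un corps fini
(d'apr\`es T.~Honda)}, S\'eminaire Bourbaki 1968/69, expos\'e~352.

\bibitem{tsimerman:jacobian}
J.~Tsimerman,
{\it The existence of an abelian variety over $\Qbar$ isogenous to no Jacobian},
Ann. of Math. (2) {\bf 176} (2012), 637--650.

\bibitem{tsimerman:ao}
J.~Tsimerman,
{\it The Andr\'e--Oort conjecture for $\CA_g$},
Ann. of Math. (2) {\bf 187} (2018), 379--390.

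\bibitem{zink}
Th.~Zink,
{\it Isogenieklassen von Punkten von Shimuramannigfaltigkeiten mit Werten in
einem endlichen K\"orper}, Math. Nachr. {\bf 112} (1983), 103--124.

\bibitem{zywina}
D.~Zywina,
{\it Families of abelian varieties and large Galois images}, arXiv:1910.14174.

\end{thebibliography}

\end{document}
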